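\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}[thm]{Example}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\bZ}{{\mathbf Z}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\bD}{{\mathbb D}}
\newcommand{\tube}[1]{\mathopen{]}#1\mathclose{[}}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\dimtot}{dim\,tot}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Characteristic cycles of constructible sheaves\\ over a valued field}
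\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be smooth over the ring of integers of an algebraically closed non-archimedean field of residue characteristic $p>0$, in equal or mixed characteristic. To a constructible sheaf on the generic fiber and a scale in the maximal ideal we attach an integral cycle on the cotangent bundle of the special fiber. It need not be conical. It satisfies an index formula and a Milnor formula for every function, whether or not the characteristic points are isolated. For a constant family it is Saito's characteristic cycle.

The cycle jumps at finitely many scales. The jumps give an exact formula for the characteristic cycle of nearby cycles in every dimension.
\end{abstract}

Saito \cite{CC} attached to a constructible complex $\cF$ on a smooth variety over a perfect field a cycle $CC\cF$ on the cotangent bundle, carried by Beilinson's singular support \cite{Be}. It is determined by the Milnor formula $-\dimtot\phi_x(\cF,f)=(CC\cF,df)_x$ at isolated characteristic points. On a projective variety, its intersection number with the zero section is the Euler characteristic. We extend both formulas to smooth schemes over a valuation ring, and we allow arbitrary characteristic loci.

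Such an extension is called for when $\cF$ degenerates. Over the complex numbers, the characteristic cycle of the nearby cycles $\Psi\cF$ is the specialization $\spe CC\cF$ \cite{Gi}. In residue characteristic $p$ this is false. For relative curves, the formula of Deligne--Laumon \cite{DL} and Kato \cite{Ka}, reinterpreted by Hu \cite{Hu}, supplies a correction term given by a differential form on the special fiber. In higher dimension even semi-continuity fails \cite{HY}.

Let $K$ be a complete algebraically closed non-archimedean field with valuation ring $\cO$, maximal ideal $\fm$ and residue field $k$ of characteristic $p>0$. Let $X$ be smooth of relative dimension $n$ over $\cO$, and let $\cF$ be a constructible complex on $X_K$. Let $\cL$ be the Artin--Schreier sheaf if $K$ has characteristic $p$, and Ramero's analogue \cite{Ra} if $K$ has characteristic $0$. For $0\neq a\in\fm$ and a function $f$ on $X$, put
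\[
\Psi_a(\cF,f)=\Psi\bigl(\cF\otimes\cL(-f/a)\bigr).
\]
We construct a closed subset $SS_a\cF\subset T^*X_k$ purely of dimension $n$, and a $\bZ$-linear combination $CC_a\cF$ of its components (Theorems \ref{thmM} and \ref{thmZ}). For every $f$, the complex $\Psi_a(\cF,f)$ is supported on $S=df^{-1}(SS_a\cF)$, and
\begin{equation}
\bigl(CC\,\Psi_a(\cF,f),T^*_{X_k}X_k\bigr)=(CC_a\cF,df)
\quad\text{in }\CH_0(S)
\tag{\ref{eqgen}}
\end{equation}
(Theorem \ref{thmgen}). At an isolated point $x$ of $S$, this is the Milnor formula
\begin{equation}
\dim\Psi_a(\cF,f)_x=(CC_a\cF,df)_x,
\tag{\ref{eqMil}}
\end{equation}
which characterizes $CC_a\cF$. For $f=0$ and $X$ proper, it gives the index formula
\begin{equation}
\chi(X_K,\cF)=(CC_a\cF,T^*_{X_k}X_k).
\tag{\ref{eqEP}}
\end{equation}
If $(X,\cF)$ is a constant family, then $CC_a\cF$ is Saito's cycle for every $a$, and the last two formulas become his (Corollary \ref{corconst}).

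In general $CC_a\cF$ depends on $a$ (Theorem \ref{thmwall}). It equals $CC\,\Psi\cF$ for $|a|$ near $1$ and $\spe CC\cF$ for $|a|$ near $0$. It is conical except at finitely many radii $|b_1|,\ldots,|b_r|$, which we call the walls. If $A^0$ and $A^\infty$ denote the limits of the dilates $\lambda A$ of a cycle $A$ as $\lambda\to0$ and $\lambda\to\infty$, we have the equality of cycles
\begin{equation}
\spe CC\cF-CC\,\Psi\cF=\sum_{i=1}^r\bigl((CC_{b_i}\cF)^0-(CC_{b_i}\cF)^\infty\bigr).
\tag{\ref{eqjump}}
\end{equation}
Thus the non-conical cycles take over the role of Kato's differential form. Each term on the right is rationally equivalent to zero, so the complex formula survives in the Chow group, with integer coefficients (Corollary \ref{corsp}).

The closest earlier work is Abe's \cite{Ab1,Ab2}. He proves Saito's push-forward conjecture after inverting $p$, and with it the index formula for proper varieties. He also shows that the characteristic class in $\CH_0[1/p]$ commutes with nearby cycles in equal characteristic. He remarks that a version of this on the cotangent bundle cannot be expected unless the definition of the characteristic cycle is changed. Formula (\ref{eqjump}) is such a version, and it holds in mixed characteristic as well. Over a field, Bao, Xiong and Yang \cite{BXY} prove a non-isolated Milnor formula for quasi-affine varieties, with values in \'etale cohomology. The microlocal theories of \cite{OT,SXY,Zh} concern conical objects and are not used here.

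Several ideas are borrowed. Localizing a sheaf by a rapidly oscillating Artin--Schreier twist is Laumon's method of stationary phase \cite{La}, and Abe uses it with generic functions. Testing ramification by small translations comes from Abbes and Saito \cite{AS}, and the scale $a$ imitates Planck's constant in semi-classical analysis. The dimension counts with two points and the argument for integrality are Beilinson's, and the construction of a cycle from a flat function is Saito's. The main new steps are Proposition \ref{prjet}, which shows that only the differential of $f$ matters, and the analysis of the dependence on $a$.

The theory is geometric. If $\cF$ is defined over a discretely valued field, we do not compute the Swan conductor of the inertia action on $\Psi\cF$. Nor do we reprove Saito's theorems: his Milnor formula is used to identify the two extreme values of $CC_a\cF$, and (\ref{eqEP}) rests on the index formula over $k$.

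Section \ref{s1} prepares the results on nearby cycles. In Section \ref{s2} we define $SS_a\cF$ and bound its dimension, and in Section \ref{s3} we construct $CC_a\cF$. Section \ref{s4} treats the variation with the scale and the integrality. The general Milnor formula and the index formula are proved in Section \ref{s5}.

\tableofcontents

\section{Nearby cycles over a valuation ring}\label{s1}

We keep $K,\cO,\fm,k$ as above; the absolute value of $K$ is non-trivial. An {\em extension} of $K$ is a field $K'$ of the same kind containing $K$ isometrically, and we write $\cO',\fm',k'$ accordingly. An $\cO$-scheme is separated and of finite presentation.

The coefficient field is $\Lambda=\overline{\mathbf F}_\ell$ with $\ell\neq p$, and constructible complexes are understood to come from a finite subfield. For complexes of finite tor-dimension over a finite local ring, one first reduces to the residue field. The dimension of a complex of vector spaces means its Euler characteristic. References to \cite{CC} follow the published numbering, in which vanishing toposes occupy Section 2.

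\subsection{Families}

We write ULA for universally locally acyclic.

\begin{thm}[{\cite[Theorems 1.6, 1.7, Proposition 1.8]{HS}}]\label{thmHS}
Let $Y\to T$ be a separated morphism of finite presentation of quasi-compact quasi-separated $\bZ[1/\ell]$-schemes.

{\rm 1.} A constructible complex on $Y$ is ULA over $T$ if it is so after base change to every valuation ring of rank one with algebraically closed fraction field.

{\rm 2.} Let $T$ be the spectrum of a valuation ring, of any rank, with algebraically closed fraction field, and let $j$ be the inclusion of the generic fiber. Then $Rj_*$ is an equivalence from constructible complexes on the generic fiber to ULA complexes on $Y$, with inverse $j^*$. It commutes with flat base change between such rings, with duality and with external products.

{\rm 3.} The category of ULA complexes on $Y\times_TT'$ takes cofiltered limits of affine $T$-schemes $T'$ to colimits.
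\end{thm}

For an $\cO$-scheme $Y$ and a constructible complex $\cG$ on $Y_K$, put $\Psi\cG=(Rj_*\cG)|_{Y_k}$. This functor is perverse $t$-exact by \cite[Theorem 1.9]{HS}.

A {\em family} consists of a morphism $Y\to T$ of $\cO$-schemes, with $T$ affine, and a constructible complex $\cG$ on $Y_K$ that is ULA over $T_K$. For an extension $K'$ and $t\in T(\cO')$, let $\cG_t$ be the pull-back of $\cG$ to the generic fiber of the $\cO'$-scheme $Y_t$. The words ``for every $t$'' refer to all extensions.

\begin{lm}\label{lmnull}
If $\Psi\cG_t=0$ for every $t$, then $j_!\cG$ is ULA over $T$. If moreover $T$ is smooth over $\cO$, then $\Psi\cG=0$.
\end{lm}

\begin{proof}
We apply Theorem \ref{thmHS}.1. There is nothing to check for a valuation ring mapping into $T_K$ or into $T_k$. The completion of any other is a ring $\cO'$, and there $j_!\cG_t=Rj_*\cG_t$ is ULA. If $T$ is smooth, then $j_!\cG$ is also ULA over $\cO$, and hence equals $Rj_*\cG$.
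\end{proof}

\begin{pr}\label{prmodel}
Given a family, there exist a flat affine $\cO$-scheme $T'$ over $T$ and a ULA complex $\cH$ on $Y\times_TT'$ with the following properties:

{\rm (1)} Over $T'_K$, the complex $\cH$ is the pull-back of $\cG$.

{\rm (2)} For every extension, $T'(\cO')\to T(\cO')$ is surjective.
\end{pr}

By Theorem \ref{thmHS}.2, $\Psi\cG_t$ is then the fiber of $\cH$ at the reduction of any lifting of $t$. By flatness, every geometric point of $T'_k$ is such a reduction, after enlarging its field.

\begin{proof}
Call a pair $(T',\cH)$ satisfying (1), with $T'$ affine but not necessarily flat, a model. A finite disjoint union of models is a model. Suppose that no model satisfies (2). For each finite set $I$ of isomorphism classes of models, choose an extension $K_I$ and a point $t_I\in T(\cO_I)$ lifting to no member of $I$. Take an ultrafilter containing, for each model, the set of those $I$ to which it belongs. The ultraproduct $R$ of the $\cO_I$ is a valuation ring with algebraically closed fraction field, and $(t_I)\in T(R)$.

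By Theorem \ref{thmHS}.2, the pull-back of $\cG$ to the generic point of $R$ extends to a ULA complex over $R$. By the same statement for the valuation ring $R\otimes_{\cO}K$, the extension agrees with the pull-back of $\cG$ over that ring. By Theorem \ref{thmHS}.3, the point $(t_I)$ therefore lifts to some model $T'$. Since $T'$ is of finite presentation, almost all $t_I$ lift to $T'$, which is a contradiction.

Finally, replace $T'$ by the closure of $T'_K$. This is flat and of finite type over $\cO$, hence of finite presentation.
\end{proof}

Let $W$ be quasi-finite over $T_k=\bA^N_k$. As in \cite[Definition 2.1]{CC}, we call a function $m$ on $W$ {\em flat} if
\begin{equation}
m(w)=\sum_{z\in W_{(w)}\times_{T_{k,(s)}}r}m(z)
\label{eqflat}
\end{equation}
for every geometric point $w$ of $W$, where $s$ is its image and $r$ is a geometric generic point of the strict localization $T_{k,(s)}$. A flat function is determined by its values over the generic point of $T_k$.

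\begin{pr}\label{prflat}
Consider a family over $T=\bA^N_{\cO}$. Let $W\subset Y_k$ be closed and quasi-finite over $T_k$, and suppose that $\Psi\cG_t$ vanishes outside $W$ for every $t$. Let $w$ be a geometric point of $W$, and let $t$ lift its image $s$. Then $m^q(w)=\dim H^q(\Psi\cG_t)_w$ depends only on the point of $W$ under $w$, and the function $m^q$ is flat.
\end{pr}

\begin{proof}
By Lemma \ref{lmnull}, $\cG'=j_!\cG$ is ULA outside $W$. By Theorem \ref{thmHS}.3, the data and this property descend to affine space over a finitely generated subring of $\cO$. There \cite[Proposition 2.8]{CC}, which builds on \cite[Proposition 6.1]{Or}, applies, and its conclusions pull back to $T$. They say that the nearby cycles $R\Psi\cG'$ over the base $T$ commute with all base changes, and that for a specialization $r\gets u$ in $T_{(s)}$ there is a distinguished triangle
\[
R\Psi\cG'_{w\gets r}\to R\Psi\cG'_{w\gets u}\to
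\bigoplus_{z\in W_{(w)}\times_{T_{(s)}}r}R\Phi\cG'_{z\gets u}\to.
\]
Take $u$ generic and denote the middle term by $M_w$. Its isomorphism class depends only on the point under $w$.

If $r$ is the image of $\Spec K'$ under $t$, the first term is $(\Psi\cG_t)_w$ by base change. The third is zero, because $W$ has no point over $T_K$. Thus $(\Psi\cG_t)_w\simeq M_w$. If $r$ is a geometric generic point of the special fiber, the first term is zero by base change, and we obtain $M_w\simeq\bigoplus_zM_z$.
\end{proof}

\subsection{Tubes and the character sheaf}

We use the \'etale cohomology of analytic spaces \cite{B1}: the stalks of $Rf_!$ are the compactly supported cohomology of the geometric fibers, the projection formula holds, and $R\Gamma_c$ is invariant under extensions and under analytification.

For an $\cO$-scheme $Y$, let $\tube{Y_k}$ be the generic fiber of its formal completion, and let $\tube{U}$ be the inverse image of $U\subset Y_k$ under reduction. By \cite[\S\S4--5]{B2}, the complex $\Psi\cG$ depends only on $\cG|_{\tube{Y_k}}$, and $R\Gamma(U,\Psi\cG)=R\Gamma(\tube U,\cG)$ for $U$ open. For a closed point $y$, the complement of $\tube y$ is the compact domain $\tube{Y_k-\{y\}}$. The localization triangles and duality therefore give
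\begin{equation}
i_y^!\Psi\cG=R\Gamma_c(\tube y,\cG),\qquad
(\Psi\cG)_y=R\Gamma_c(\tube y,\bD\cG)^\vee .
\label{eqtube}
\end{equation}

\begin{lm}\label{lmav}
Let $H$ be an analytic group whose underlying space is a closed polydisc. Let $H$ act on a Hausdorff analytic space $U$, and let $\cG$ be a bounded complex on $U$. Suppose that for every point $z$ of $U$ with values in an extension, the pull-back of $\cG$ by $h\mapsto hz$ has no cohomology on $H$. Then $R\Gamma_c(U,\cG)=0$.
\end{lm}

\begin{proof}
Let $\mu\colon H\times U\to U$ be the action. The hypothesis says $R{\rm pr}_{2!}\mu^*\cG=0$. The automorphism $(h,z)\mapsto(h,hz)$ identifies $R\Gamma_c(H\times U,\mu^*\cG)$ with $R\Gamma(H,\Lambda)\otimes R\Gamma_c(U,\cG)=R\Gamma_c(U,\cG)$.
\end{proof}

For $c\in\fm$, let $G_c=\Spec K[t,1/(1+ct)]$ with the group law $t+t'+ctt'$.

\begin{lm}\label{lmL}
There is a locally constant sheaf $\cL$ of rank one on the analytic affine line with the following properties:

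{\rm (1)} $\cL(t+t')\simeq\cL(t)\otimes\cL(t')$.

{\rm (2)} On the closed unit disc, $\cL$ comes from a sheaf on the formal affine line whose reduction is a non-trivial Artin--Schreier sheaf $\bar\cL$.

{\rm (3)} For $a\in K^\times$, the restriction of $\cL(t/a)$ to the closed unit disc extends to a multiplicative algebraic sheaf $\cL_a$ on some $G_c$. In characteristic $p$ it is an Artin--Schreier sheaf and $c=0$. In characteristic $0$ it is a Kummer sheaf in $1+ct$ and $c\neq0$.
\end{lm}

\begin{proof}
In characteristic $p$, take an Artin--Schreier sheaf. In characteristic $0$, put $\varpi=\zeta_p-1$. Following \cite{Ra}, push out the $\mu_{p^\infty}$-torsor $\log u=\varpi t$, $|u-1|<1$, by an injective character $\mu_{p^\infty}\to\Lambda^\times$. Property (1) is clear. On $|t|\le1$, the torsor is induced from $u^p=\exp(p\varpi t)$. Substituting $u=1+\varpi z$ and dividing by $p\varpi$ gives an equation with reduction $z-z^p=t$. This proves (2).

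For (3), put $c=p^m\varpi/a$ with $m$ large. On $|t|\le1$, the sheaf $\cL(t/a)$ comes from $u^{p^m}=\exp(ct)$. The function $g=(ct-\log(1+ct))/p^m$ tends uniformly to $0$ as $m\to\infty$. Hence $\exp(ct)/(1+ct)$ is the $p^m$-th power of $\exp g$, and the torsor is isomorphic to $u^{p^m}=1+ct$.
\end{proof}

We fix $\cL$. By (2), it is trivial on the open unit disc and has no cohomology on the closed one. By (1) and Lemma \ref{lmav},
\begin{equation}
R\Gamma_c(B,\cL)=0
\label{eqzero}
\end{equation}
for every closed disc $B$ of radius $\ge1$ and every open disc $B$ of radius $>1$.

For a function $f$ on an $\cO$-scheme $Y$, we also write $\cL(f/a)$ for the algebraic sheaf $f^*\cL_a$. In doing so we tacitly remove the zero locus of $1+cf$, which does not meet $Y_k$. The two meanings agree on $\tube{Y_k}$, so we may use (1) when computing nearby cycles. By (2),
\begin{equation}
\Psi(\cG\otimes\cL(f))\simeq\Psi\cG\otimes\bar\cL(\bar f).
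\label{eqtwist}
\end{equation}

\section{Singular support at a given scale}\label{s2}

From now on, $X$ is a smooth $\cO$-scheme of pure relative dimension $n$, $\cF$ is a constructible complex on $X_K$, and $0\neq a\in\fm$. By {\em coordinates} we mean an \'etale morphism $y=(y_1,\ldots,y_n)\colon X\to\bA^n_{\cO}$. They exist locally.

\subsection{Dependence on the differential}

\begin{df}
A {\em test} consists of an extension $K'$, an \'etale morphism $U\to X_{\cO'}$ and a function $f$ on $U$. We put $\Psi_a(\cF,f)=\Psi(\cF\otimes\cL(-f/a))$, a complex on $U_{k'}$, and write $df$ for the differential of $\bar f$. We define $SS_a\cF\subset T^*X_k$ to be the set of images of the covectors $df(x)$, for all tests and all $x\in U(k')$ with $\Psi_a(\cF,f)_x\neq0$.
\end{df}

\begin{pr}\label{prjet}
Suppose that $X$ has coordinates $y$. Let $f$ and $f'$ be functions on an \'etale neighborhood of $x\in X(k)$ with $df(x)=df'(x)$. If $\Psi_a(\cF,f')_x\neq0$, there are an extension $K'$ and $\eta\in(\fm')^n$ such that $\Psi_a(\cF,f+\langle\eta,y\rangle)_x\neq0$.
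\end{pr}

\begin{proof}
Suppose that there is no such $\eta$. After a translation, $y$ identifies $D=\tube x$ with the open unit polydisc. Let $D'$ be a second copy with coordinates $\eta$, and put $\cG=\bD\cF\otimes\cL(f/a)$. By (\ref{eqtube}),
\begin{equation}
R\Gamma_c\bigl(D_{K'},\cG\otimes\cL(\langle\eta,y\rangle/a)\bigr)=0
\quad\text{for all $K'$ and all }\eta\in D'(K').
\label{eqhyp}
\end{equation}

Let $z$ be a point of $D$ with values in an extension, which we take as the ground field. Let $B\subset D$ be the closed polydisc $|y-z|\le|a|$. On $D\times D'$ consider
\[
{\mathcal E}=\cG\otimes\cL(\langle\eta,y-z\rangle/a).
\]
Projecting to $D'$ and using (\ref{eqhyp}), we get $R\Gamma_c(D\times D',{\mathcal E})=0$. For $y\notin B$, some $|y_i-z_i|$ exceeds $|a|$. Hence $R\Gamma_c(\{y\}\times D',{\mathcal E})=0$ by (\ref{eqzero}) and the K\"unneth formula. It follows that $R\Gamma_c(B\times D',{\mathcal E})=0$. On $B\times D'$ we have $|\langle\eta,y-z\rangle/a|<1$, so ${\mathcal E}$ is the pull-back of $\cG$ there. Therefore $R\Gamma(B,\cG)=0$.

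The function $q=f'-f$ is a power series in $y-z$ with integral coefficients, and its linear coefficients lie in the maximal ideal. Thus $|q-q(z)|<|a|$ on $B$, and $\cL(q/a)$ is trivial on $B$. So $R\Gamma(B,\bD\cF\otimes\cL(f'/a))=0$ for every $z$. Lemma \ref{lmav}, applied to the translations by $|h|\le|a|$, gives $R\Gamma_c(D,\bD\cF\otimes\cL(f'/a))=0$. By (\ref{eqtube}), this contradicts the hypothesis.
\end{proof}

\begin{cor}\label{corcons}
{\rm 1.} The set $SS_a\cF$ is constructible, and its formation commutes with extensions and with \'etale pull-back.

{\rm 2.} Suppose that $X$ has coordinates. If $f$ is a test and $df(x)$ lies over $SS_a\cF$, then $\Psi_a(\cF,f+\langle\eta,y\rangle)_x\neq0$ for some $\eta$ with entries in the maximal ideal of a further extension.
\end{cor}

\begin{proof}
We may assume that $X$ has coordinates. Let $T=\bA^n_{\cO}$ have coordinates $\xi$. The complex $\cF\otimes\cL(-\langle\xi,y\rangle/a)$ defines a family $X\times T\to T$, since every constructible complex over a field is ULA \cite[Corollaire 2.16]{De}. Take $(T',\cH)$ as in Proposition \ref{prmodel}. Let $Z\subset X_k\times T_k=T^*X_k$ be the image of the set of points of $X_k\times T'_k$ where the stalk of $\cH$ is non-zero. It is constructible.

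A geometric point $(x,\bar\xi)$ lies over $Z$ if and only if $\Psi_a(\cF,\langle\xi,y\rangle)_x\neq0$ for some lifting $\xi$ of $\bar\xi$ over some extension. Proposition \ref{prjet} with $f$ linear shows that $Z=SS_a\cF$, and this description gives 1. The same proposition with $f'$ linear gives 2.
\end{proof}

\subsection{Dimension}

For a linear system $V_0$ of functions on a smooth scheme over an algebraically closed field, we consider the following condition.
\begin{itemize}
\item[(E)] The $1$-jets at any one closed point, or at any two distinct closed points, can be prescribed arbitrarily in $V_0$.
\end{itemize}
For a closed subset $Z$ of the cotangent bundle, put $\widetilde Z=\{(x,f)\mid df(x)\in Z\}$, where $f$ runs over $V_0$.

\begin{lm}\label{lmtwo}
Suppose that the scheme has pure dimension $n$, and that $V_0$ has dimension $N$ and satisfies {\rm (E)}.

{\rm 1.} If $Z$ is irreducible of dimension $n+d$ with $d\ge0$, then $\widetilde Z$ is irreducible of dimension $N+d$ and dominates $V_0$.

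{\rm 2.} If $\dim Z\le n$ and $f$ is generic, then $df^{-1}(Z)$ is finite and $f$ is injective on it.

{\rm 3.} If $\dim Z\le n$, then for every covector $\xi$ at a closed point $x$ there is $f\in V_0$ such that $df(x)=\xi$ and $df^{-1}(Z)$ is finite.
\end{lm}

\begin{proof}
By (E), $\widetilde Z$ is an affine bundle of rank $N-n$ over $Z$. Also, the triples $(x,x',f)$ with $x\neq x'$ and $df(x),df(x')\in Z$ form a variety of dimension at most $N+2(\dim Z-n)$. The further condition $f(x)=f(x')$ lowers this bound by one, which proves 2.

In 1, if $\widetilde Z$ is not dominant, its generic fiber over its image has dimension $e>d$. The triples then have dimension at least $N+d+e>N+2d$, a contradiction. In 3, the functions with $df(x)=\xi$ form an affine space of dimension $N-n$. The pairs $(x',f)$ with $x'\neq x$, $f$ in this space and $df(x')\in Z$ have dimension at most $N-n$. So a general $f$ in this space will do.
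\end{proof}

Suppose that $X$ is affine with coordinates. A {\em test space} is a free $\cO$-submodule $V\subset\Gamma(X,\cO_X)$ of finite rank, containing $y_1,\ldots,y_n$, such that $V_k$ satisfies (E). Polynomials of degree $\le3$ in an affine embedding satisfy (E) \cite[Lemma 3.19]{CC}. So every finite set of functions lies in a test space.

We regard $V$ as an affine space over $\cO$, and call $f\in V(\cO')$ {\em generic} if $\bar f$ lies over the generic point of $V_k$. Let $K_V$ be a completed algebraic closure of the function field $K(V)$ with the Gauss norm. Its residue field $k_V$ is an algebraic closure of $k(V)$. The tautological function $f_V$ is generic, and every generic function is its image under an isometric embedding of $K_V$. By Lemma \ref{lmtwo},
\begin{equation}
\text{an $n$-cycle $A$ on $T^*X_k$ is determined by the $0$-cycle $(A,df_V)$.}
\label{eqinj}
\end{equation}
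Indeed, each component contributes a non-zero cycle, and distinct components contribute at distinct points.

\begin{thm}\label{thmdim}
The closure of $SS_a\cF$ has dimension at most $n$.
\end{thm}

\begin{proof}
We may assume that $X$ is affine with coordinates. Choose a test space $V$ and put $P=\Psi_a(\cF,f_V)$. We first show that $P$ has finite support.

Let $g\in V$. The translation $f_V\mapsto f_V+ag$ is an isometry of $K(V)$ inducing the identity on $k(V)$. It extends to an isometry of $K_V$. We may take the extension to induce the identity on $k_V$, because the decomposition group surjects onto ${\rm Aut}(k_V/k(V))$. Hence, by (\ref{eqtwist}),
\[
P\simeq\Psi_a(\cF,f_V+ag)\simeq P\otimes\bar\cL(-\bar g).
\]
Suppose that a cohomology sheaf of $P$ restricts to a non-zero locally constant sheaf ${\mathcal E}$ on a smooth connected subvariety $Y\subset X_{k_V}$ of positive dimension. Some $y_i$ is non-constant on $Y$. For every $\lambda\in k$ we have ${\mathcal E}\simeq{\mathcal E}\otimes\bar\cL(\lambda y_i)$, so $\bar\cL(\lambda y_i)|_Y$ is a subsheaf of ${\mathcal E}nd({\mathcal E})$. These sheaves of rank one therefore fall into finitely many isomorphism classes. But $\pi_1(Y)\to\pi_1(\bA^1_{k_V})$ has open image, so only finitely many of them are trivial. As $k$ is infinite, this is a contradiction.

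Now suppose that the closure of $SS_a\cF$ has a component $Z$ of dimension $n+d$ with $d>0$. By Corollary \ref{corcons}.1, its generic point lies in $SS_a\cF$. Take a geometric generic point $(x,\bar f)$ of $\widetilde Z$. By Corollary \ref{corcons}.2, $\bar f$ has a lifting $f\in V(\cO')$ with $\Psi_a(\cF,f)_x\neq0$. By Lemma \ref{lmtwo}.1, $f$ is generic and $x$ has transcendence degree $d$ over $k_V$. Since $\Psi_a(\cF,f)$ is a base change of $P$, this contradicts the finiteness of the support.
\end{proof}

\section{The characteristic cycle and the Milnor formula}\label{s3}

\begin{thm}\label{thmM}
{\rm 1.} The set $SS_a\cF$ is closed and purely of dimension $n$.

{\rm 2.} There is a unique $\bZ[1/p]$-linear combination $CC_a\cF$ of its irreducible components such that
\begin{equation}
\dim\Psi_a(\cF,f)_x=(CC_a\cF,df)_x
\label{eqMil}
\end{equation}
for every test $f$ and every isolated point $x$ of $df^{-1}(SS_a\cF)$. It commutes with extensions and with \'etale pull-back.

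{\rm 3.} If $\cF$ is perverse, every component has a positive coefficient. In general, $SS_a\cF=\bigcup_qSS_a({}^p\cH^q\cF)$.
\end{thm}

The coefficients are shown to be integers in Theorem \ref{thmZ}.

\begin{proof}
Suppose first that $X$ is affine with coordinates, and choose a test space $V$. Let $Z$ be the closure of $SS_a\cF$, and let $Z_i$ be its components of dimension $n$. Let $W\subset\widetilde Z$ be the open subset where $\widetilde Z\to V_k$ is quasi-finite. By Theorem \ref{thmdim} and Lemma \ref{lmtwo}, the points of $W$ over the generic point of $V_k$ are exactly the generic points $w_i$ of the $\widetilde Z_i$.

Remove $\widetilde Z-W$ from $X\times V$, and apply Proposition \ref{prflat} to the family $\cF\otimes\cL(-f/a)$ over $V$. We obtain flat functions
\[
m=\sum_q(-1)^qm^q,\qquad m^+=\sum_qm^q
\]
on $W$, with $m(x,\bar f)=\dim\Psi_a(\cF,f)_x$ for every lifting $f$ of $\bar f$.

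1. By Lemma \ref{lmtwo}.3, every geometric point of $Z$ is of the form $df(x)$ with $(x,\bar f)$ in $W$. By Corollary \ref{corcons}.2, it lies over $SS_a\cF$ if and only if $m^+(x,\bar f)>0$. By (\ref{eqflat}), this holds if and only if $(x,\bar f)$ lies on some $\widetilde Z_i$ with $m^+(w_i)>0$. So $SS_a\cF$ is the union of the corresponding $Z_i$. In particular $SS_a\cF=Z$, and $m^+(w_i)>0$ for all $i$.

2. The intersection number $(Z_i,df)_x$ is the alternating sum of the lengths of the Tor modules of the local ring of $\widetilde Z_i$ against the residue field of $V_k$ at $\bar f$. By \cite[Lemma 2.3]{CC}, it is a flat function on $W$. Its value at $w_i$ is the inseparable degree $e_i$ of $k(w_i)$ over $k(V)$, and it vanishes at the other $w_j$. Put
\[
CC_a\cF=\sum_i\frac{m(w_i)}{e_i}\,[Z_i].
\]
The two sides of (\ref{eqMil}) are flat and agree at all $w_i$. Hence (\ref{eqMil}) holds for all $f\in V(\cO')$.

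By (\ref{eqinj}), the formula for $f_V$ alone determines the cycle. It is therefore unchanged when $V$ is enlarged. So (\ref{eqMil}) holds for all functions on $X_{\cO'}$, and the cycle commutes with extensions.

Let $U\to X$ be \'etale with $U$ affine, and let $Z'$ be a component of the inverse image of $Z_i$. At some point of $U_{k_V}$, the section $df_V$ meets $Z'$ and no other component of $SS_a(\cF|_U)$. Comparing (\ref{eqMil}) on $U$ at this point with (\ref{eqMil}) on $X$ at its image shows that $Z'$ and $Z_i$ have the same coefficient. Thus the cycles glue for general $X$, and (\ref{eqMil}) holds for all tests.

3. If $\cF$ is perverse, then $\Psi_a(\cF,f_V)$ is perverse with finite support, so $m(w_i)=m^+(w_i)>0$. The last assertion holds because $\Psi_a(-,f)$ is $t$-exact and a complex vanishes on an open set exactly when its perverse cohomology does.
\end{proof}

\begin{lm}\label{lmele}
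{\rm 1.} For $u\in\cO^\times$, we have $CC_{ua}\cF=\bar u\cdot CC_a\cF$, the image under multiplication by $\bar u$ on the fibers.

{\rm 2.} For a function $g$ on $X$, the cycle $CC_a(\cF\otimes\cL(g/a))$ is the translate of $CC_a\cF$ by $dg$.

{\rm 3.} For a closed immersion $i\colon X\to X'$ of smooth $\cO$-schemes, $CC_a(i_*\cF)$ is the inverse image of $CC_a\cF$ in $T^*X'_k|_{X_k}$.

{\rm 4.} We have $CC_a(\cF\boxtimes\cG)=CC_a\cF\times CC_a\cG$.
\end{lm}

\begin{proof}
Assertions 1, 2 and 3 follow from (\ref{eqinj}), (\ref{eqMil}) and the identities
\begin{gather*}
\Psi_{ua}(\cF,f)=\Psi_a(\cF,f/u),\qquad
\Psi_a(\cF\otimes\cL(g/a),f)=\Psi_a(\cF,f-g),\\
\Psi_a(i_*\cF,f)=i_*\Psi_a(\cF,f|_X).
\end{gather*}
For 4, the K\"unneth formula gives $\Psi_a(\cF\boxtimes\cG,f+g)=\Psi_a(\cF,f)\boxtimes\Psi_a(\cG,g)$ for functions $f$ and $g$ on the two factors. Linear $f$ and $g$ show, by Corollary \ref{corcons}.2, that $SS_a(\cF\boxtimes\cG)\subset SS_a\cF\times SS_a\cG$. Generic $f$ and $g$ then determine the coefficient of each component of the product.
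\end{proof}

\section{Variation with the scale}\label{s4}

For an irreducible closed subset $Z\subset T^*X_K$ of dimension $n$, let $\spe Z$ be the cycle of the special fiber of its reduced closure in $T^*(X/\cO)$. We extend $\spe$ linearly. Saito's cycle $CC\cF$ on $T^*X_K$ commutes with extensions, by \cite[Theorem 1.4]{Be} and its Milnor formula.

\subsection{Small scales}

\begin{lm}\label{lmnonst}
Let $\pi\colon Y\to\bA^1_{\cO}$ be a morphism of $\cO$-schemes, and let $\cG$ be a constructible complex on $Y_K$ that is ULA relative to $\pi$. Then $\Psi(\cG\otimes\cL(\pi/a))=0$ for all sufficiently small $|a|$.
\end{lm}

\begin{proof}
Fix $0\neq\epsilon\in\fm$. Let $T=\bA^2_{\cO}$ have coordinates $(r,\delta)$, and put
\[
{\mathcal Y}=\{(y,s,r,\delta)\in Y\times\bA^1\times T\mid\pi(y)=r+\delta s\},
\qquad{\mathcal E}=\cG\otimes\cL(s/\epsilon).
\]
Since ${\mathcal Y}\to\bA^1\times T$ is a base change of $\pi$, this is a family over $T$. At a point $t=(r,0)$, the complex ${\mathcal E}_t$ is an external product with $\cL(s/\epsilon)$. The latter has no nearby cycles by (\ref{eqtube}) and (\ref{eqzero}), so $\Psi{\mathcal E}_t=0$.

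Take $(T',\cH)$ as in Proposition \ref{prmodel}, and let $B\subset T'_k$ be the set of points where the fiber of $\cH$ is non-zero. It is constructible. It is stable under generization because $\cH$ is ULA. So $B$ is open and $\tube B$ is compact. We have just seen that $\delta$ has no zero on $\tube B$, so $|\delta|$ is bounded below there. Hence $\Psi{\mathcal E}_t=0$ for all $t=(r,\delta)$ with $|\delta|$ small enough, uniformly in $r$ and in the extension.

Fix such a $\delta\neq0$ in $\fm$, and put $a=\delta\epsilon$. The fiber of ${\mathcal Y}$ over $\delta$ is $Y\times\bA^1$, mapping to the $r$-line by $r=\pi(y)-\delta s$. On it we have $\cL(\pi/a)\simeq\cL(r/a)\otimes\cL(s/\epsilon)$. Thus the pull-back of $\cG\otimes\cL(\pi/a)$ to $Y\times\bA^1$ is a family over the $r$-line with no nearby cycles on any fiber. By Lemma \ref{lmnull} it has no nearby cycles, and we conclude by smooth base change.
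\end{proof}

For a constructible complex $\cG$ on $\bA^1_K$, let $\Art_v\cG=\dimtot\phi_v(\cG,{\rm id})$ be its Artin conductor at $v$.

\begin{lm}\label{lmcurve}
For all sufficiently small $|a|$ and all $x\in\bA^1(k)$, we have
\[
\dim R\Gamma_c\bigl(\tube x,\cG\otimes\cL(t/a)\bigr)=-\sum_{v\in\cO,\ \bar v=x}\Art_v\cG .
\]
\end{lm}

\begin{proof}
Both sides are additive, and they agree for punctual $\cG$. So let $\cG$ be the extension by zero of a locally constant sheaf on the complement of a finite set. Let $\Sigma$ be the part of this set lying in $\cO$. For $v\in\Sigma$, choose a sheaf $\cG_v$ on $\bA^1_K$ that is isomorphic to $\cG$ on the henselization at $v$, locally constant outside $v$, and tame at infinity. In characteristic $p$ this is the Katz--Gabber extension \cite{Kz}. Choose $0\neq\epsilon\in\fm$ so small that the discs $B_v=\{|t-v|\le|\epsilon|\}$ are disjoint and $\cG\simeq\cG_v$ on $B_v$.

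There is $\delta$ with $0<|\delta|<|\epsilon|$ such that the following holds for all points $z$ with values in an extension.

(1) If $|z|\le1$ and $z$ lies in no $B_v$, then $\cG$ is constant on the closed disc with center $z$ and radius $|\delta|$.

(2) If $z\notin B_v$, then $\cG_v$ is constant on the closed disc with center $z$ and radius $|\delta|\max(1,|z-v|)$.

\noindent
Indeed, by Hensel's lemma and compactness, a finite \'etale covering of an affinoid in the line splits over all discs of some fixed small radius. This proves (1), and (2) for bounded $z$. Near infinity, $\cG_v$ is trivialized by $(t-v)^{1/e}$ for some $e$ invertible in $K$, and $(1+w)^{1/e}$ converges for small $|w|$. This proves the rest of (2).

Let $|a|\le|\delta|$ and let $H$ be the disc $|t|\le|\delta|$. By (1), (\ref{eqzero}) and Lemma \ref{lmav}, the complex $\cG\otimes\cL(t/a)$ has no compactly supported cohomology on $\tube x-\bigcup B_v$. It remains to show that $R\Gamma(B_v,\cG_v\otimes\cL(t/a))$ has dimension $-\Art_v\cG$. We may assume $v=0$.

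Take $\cL_a$ on $G_c$ as in Lemma \ref{lmL}. The discs $H\subset B_0$ are subgroups of $G_c^{\rm an}$. The $H$-orbit of $z$ is the disc with center $z$ and radius $|\delta||1+cz|\le|\delta|\max(1,|z|)$. For $z\notin B_0$, the sheaf $\cG_0$ is constant on it by (2). The pull-back of $\cL_a$ by the orbit map is $\cL(t/a)|_H$, by multiplicativity. So Lemma \ref{lmav} applies to $G_c^{\rm an}-B_0$ and gives
\[
R\Gamma(B_0,\cG_0\otimes\cL(t/a))=R\Gamma_c(G_c,\cG_0\otimes\cL_a).
\]
Let $\rho$ be the generic rank of $\cG$. In characteristic $p$, the Swan conductor of $\cG_0\otimes\cL_a$ at infinity is $\rho$. The Grothendieck--Ogg--Shafarevich formula gives the dimension $-\rho-{\rm Sw}_0\cG$. In characteristic $0$, the curve $G_c-\{0\}$ is $\bP^1$ minus three points, and the dimension is $-\rho$. In both cases it is $-\Art_0\cG$.
\end{proof}

\begin{thm}\label{thmsmall}
For all sufficiently small $|a|$, we have $CC_a\cF=\spe CC\cF$.
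\end{thm}

\begin{proof}
The assertion is local. Both sides commute with closed immersions, by Lemma \ref{lmele}.3 and \cite[Lemma 5.13]{CC}. After an affine embedding and extension by zero, we may therefore assume $X=\bP^n_{\cO}$.

Let $E=\Gamma(X,\cO(3))$, of rank $N$. Choose an extension $K'$ and $g_0,g_1\in E\otimes\cO'$ whose reductions form a generic point of $E_k\times E_k$. The pair is then generic over $K$ as well. Put
\[
Y=\{g_1=tg_0\}\subset X_{\cO'}\times\bA^1,
\]
and let $\pi\colon Y\to\bA^1_{\cO'}$ be the projection, which is proper. The open subscheme $g_0\neq0$ of $Y$ is identified with the open subscheme $U=\{g_0\neq0\}$ of $X_{\cO'}$. On it $\pi$ is the function $f=g_1/g_0$.

Let $Z\subset T^*(X/\cO)$ be the closure of $SS\cF$. It is conical, with fibers of dimension $n$. Let $\Gamma\subset Y$ be the closed set of points $(x,t)$ with $d(g_1-tg_0)(x)\in Z$. Since $\pi$ is a base change of the universal family of cubic hypersurfaces, the pull-back of $\cF$ is ULA relative to $\pi$ on $Y_{K'}-\Gamma$ \cite[Lemmas 3.10 and 4.2.5]{CC}.

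We claim that $\Gamma\subset U$. For fixed $(x,t)$, the $1$-jet of $g_1-tg_0$ at $x$ and the value $g_0(x)$ can be prescribed independently. So on either fiber, the quadruples $(x,t,g_0,g_1)$ with $(x,t)\in\Gamma$ and $g_0(x)=0$ have dimension at most $n+1+2N-(n+2)<2N$. This proves the claim. Thus $\Gamma=df^{-1}(Z)$. Apply Lemma \ref{lmtwo}.2 to the linear system $E/g_0$, over the algebraic closure of the field generated by $g_0$. It shows that both fibers of $\Gamma$ are finite, and that $f$ is injective on $\Gamma_{k'}$.

Let $|a|$ be small. By Lemma \ref{lmnonst} applied to $Y-\Gamma$, the complex $\Psi(\cF\otimes\cL(-\pi/a))$ is supported on $\Gamma_{k'}$. Put $\cG=R\pi_*\cF$. By proper base change, $\Psi(\cG\otimes\cL(-t/a))$ is punctual, and for $x\in\Gamma_{k'}$ its stalk at $\bar f(x)$ is $\Psi_a(\cF,f)_x$. By (\ref{eqtube}) and Lemma \ref{lmcurve},
\[
\dim\Psi_a(\cF,f)_x=-\sum_{\bar v=\bar f(x)}\Art_v\cG
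=-\sum_{u\mapsto x}\dimtot\phi_u(\cF,f).
\]
Here $u$ runs over the points of $\Gamma_{K'}$ specializing to $x$. The second equality uses proper base change for vanishing cycles and the injectivity of $f$ on $\Gamma_{k'}$.

By Saito's Milnor formula \cite[Theorem 5.9]{CC}, the last expression is $\sum_u(CC\cF,df)_u$. This equals $(\spe CC\cF,df)_x$. Indeed, the closure of each component of $SS\cF$ is flat over $\cO$. Its derived intersection with $df$, localized at $x$, is therefore a perfect complex of $\cO'$-modules, and has the same Euler characteristic on both fibers.

So $CC_a\cF$ and $\spe CC\cF$ have the same intersection with $df$ at every point of $U_{k'}$. Both cycles are defined over $k$. As in (\ref{eqinj}), Lemma \ref{lmtwo} for $E/g_0$ shows that they are equal.
\end{proof}

\begin{cor}\label{corconst}
Suppose that $\cO$ contains a subfield mapping isomorphically onto $k$, and that $(X,\cF)$ is the base change of a pair $(X_0,\cF_0)$ over this subfield. Then $CC_a\cF=CC\cF_0$ and $SS_a\cF=SS\cF_0$ for every $a$.
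\end{cor}

\begin{proof}
We may assume that $K$ is the completed algebraic closure of $k((a))$. For large $r$, Theorem \ref{thmsmall} gives $CC_{a^r}\cF=CC\cF_0$. A continuous $k$-embedding $K\to K$ with $a\mapsto a^r$ is an extension, after rescaling the absolute value. Hence $CC_a\cF=CC_{a^r}\cF$. Applying this to the perverse cohomology sheaves gives the equality of supports, by Theorem \ref{thmM}.3 and \cite[Theorem 4.4, Proposition 5.14]{CC}.
\end{proof}

In particular, for a function $f$ on $X_0$ with an isolated characteristic point $x$, the left side of (\ref{eqMil}) is $-\dimtot\phi_x(\cF_0,f)$. This agrees with the rank of Laumon's local Fourier transform \cite{La}.

\subsection{Walls}

Let $A$ be an $n$-cycle on $T^*X_k$. The cycles $\lambda A$, for $\lambda\in\bG_m$, form an $(n+1)$-cycle on $T^*X_k\times\bG_m$. Take its closure in $T^*X_k\times\bP^1$, and denote the fibers at $0$ and $\infty$ by $A^0$ and $A^\infty$. They are conical, and both equal $A$ if $A$ is conical. They are rationally equivalent on the closure of $\bG_m\cdot{\rm supp}\,A$. Near $\infty$ the family is the deformation to the normal cone. So $A^\infty$ is the cycle of the normal cone of $A$ along its intersection with the zero section \cite[Chapter 5]{Fu}.

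\begin{pr}\label{prside}
{\rm 1.} Let $0\neq b\in\fm$, and let $|a|$ be sufficiently close to $|b|$. Then $CC_a\cF=(CC_b\cF)^0$ if $|a|<|b|$, and $CC_a\cF=(CC_b\cF)^\infty$ if $|a|>|b|$.

{\rm 2.} If $|a|$ is sufficiently close to $1$, then $CC_a\cF=CC\,\Psi\cF$.
\end{pr}

\begin{proof}
We may assume that $X$ is affine with coordinates. Choose a test space $V$, and write $f=f_V$, $\kappa=k_V$, and $\cO_V$ for the valuation ring of $K_V$. Put $b=1$ in case 2, and let $A$ be the asserted value. Let $(a_i)$ be a sequence of scales such that $|a_i|\to|b|$ strictly from the side in question. By (\ref{eqinj}) and (\ref{eqMil}), it suffices to find one $i$ such that the function $x\mapsto\dim\Psi_{a_i}(\cF,f)_x$ is the $0$-cycle $(A,df)$.

Choose $0\neq e\in\fm$ with $|e|\le|a_i|$ for all $i$. Apply Proposition \ref{prmodel} over $\cO_V$ to the family $\cF\otimes\cL(-\tau f/e)$ over the $\tau$-line. Let $(T',\cH)$ be the result, and lift $\tau_i=e/a_i$ to $t_i\in T'(\cO_V)$. The fiber of $\cH$ at $\bar t_i$ is $\Psi_{a_i}(\cF,f)$.

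Let $R$ be the ultrapower of $\cO_V$ for a non-principal ultrafilter on the indices. Its residue field is the ultrapower $\kappa^*$ of $\kappa$. Put $\|(c_i)\|=\lim|c_i|$, and let ${\mathfrak p}$ and ${\mathfrak q}$ be the prime ideals defined by $\|c\|<1$ and $\|c\|=0$. The completion of $R_{\mathfrak p}/{\mathfrak q}$ is the valuation ring of an extension $K'$ of $K_V$. Its residue field $k'$ is the fraction field of $\bar R=R/{\mathfrak p}$. The ring $\bar R$ is a valuation ring containing $\kappa$, with residue field $\kappa^*$.

Let $\alpha\in K'$ be the class of $(a_i)$, and let $\beta\in k'^\times$ be the reduction of the unit $\alpha/b$. The maximal ideal of $\bar R$ contains $\beta$ if $|a_i|<|b|$, and $1/\beta$ if $|a_i|>|b|$. In particular $\beta$ is transcendental over $\kappa$.

Pull back $\cH$ along $(t_i)\in T'(R)$. By Theorem \ref{thmHS}.2, its fiber over $k'$ is
\[
P=\Psi(\cF\otimes\cL(-f/\alpha)),
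\]
and its fiber $P^*$ over $\kappa^*$ is the complex of nearby cycles of $P$ over $\bar R$. We show that the function $x\mapsto\dim P^*_x$ is $(A,df)$.

In case 1, we have $P=\Psi_b(\cF,(b/\alpha)f)$, and $(b/\alpha)f$ is generic. So $P$ is punctual, with dimension function $(\beta\cdot CC_b\cF,df)$. The stalk $P^*_x$ is the direct sum of the stalks of $P$ at the points specializing to $x$. Pull back the family $\lambda\cdot CC_b\cF$ over $\bP^1$ by the smooth morphism $X_k\times V_k\to T^*X_k$, and restrict to the geometric generic point of $V_k$. We get a $1$-cycle on $X_\kappa\times\bP^1_\kappa$ whose components dominate $\bP^1$. Its fibers at $\beta$, $0$ and $\infty$ are the intersections of $df$ with $\beta\cdot CC_b\cF$, $(CC_b\cF)^0$ and $(CC_b\cF)^\infty$. Since $\beta$ specializes to $0$ or $\infty$ according to the side, the claim follows.

In case 2, (\ref{eqtwist}) gives $P=\Psi\cF\otimes\bar\cL(-\bar f/\beta)$. The intersection of $\bar R$ with the algebraic closure of $\kappa(\beta)$ is a valuation ring of rank one with residue field $\kappa$. By flat base change, we may compute $P^*$ over its completion. So $P^*$ is a base change of $\Psi_\beta(-,\bar f)$ applied to the constant family defined by $\Psi\cF$. Corollary \ref{corconst} and (\ref{eqMil}) give the claim.

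The points of $T'_\kappa$ at which the fiber of $\cH$ has dimension function $(A,df)$ form a constructible set. We have shown that it contains $(\bar t_i)\in T'(\kappa^*)$. Hence it contains $\bar t_i$ for almost all $i$.
\end{proof}

\begin{thm}\label{thmwall}
There are $b_1,\ldots,b_r\in K$ with $1>|b_1|>\cdots>|b_r|>0$ such that the following holds.

{\rm 1.} The cycle $CC_a\cF$ is conical if and only if $|a|$ is none of the $|b_i|$. It is constant on each of the $r+1$ open intervals into which the $|b_i|$ divide $(0,1)$.

{\rm 2.} Its value is $CC\,\Psi\cF$ on the uppermost interval and $\spe CC\cF$ on the lowest. Its value is $(CC_{b_i}\cF)^\infty$ just above $|b_i|$ and $(CC_{b_i}\cF)^0$ just below. Consequently,
\begin{equation}
\spe CC\cF-CC\,\Psi\cF=\sum_{i=1}^r\bigl((CC_{b_i}\cF)^0-(CC_{b_i}\cF)^\infty\bigr).
\label{eqjump}
\end{equation}
\end{thm}

We call the $|b_i|$ the {\em walls} of $\cF$.

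\begin{proof}
Pass to an extension $K'$ with residue field $k$ and $|K'^\times|={\mathbf R}_{>0}$. By Lemma \ref{lmele}.1, whether $CC_a\cF$ is conical depends only on $|a|$, and a conical $CC_a\cF$ itself depends only on $|a|$. By Proposition \ref{prside}.1, the non-conical radii have no accumulation point in $(0,1)$, and the cycle is locally constant away from them. By Proposition \ref{prside}.2 and Theorem \ref{thmsmall}, they do not accumulate at $1$ or $0$. So they are finite in number. The same results give the stated values, and (\ref{eqjump}) is a telescoping sum.

It remains to see that the walls lie in $|K^\times|$. Suppose $|b|\notin|K^\times|$. The completed algebraic closure of $K(b)$ has residue field $k$. For every $u\in\cO^\times$, it has an isometric $K$-automorphism sending $b$ to $ub$. Hence $CC_b\cF=CC_{ub}\cF=\bar u\cdot CC_b\cF$, so $CC_b\cF$ is conical.
\end{proof}

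\subsection{Integrality}

\begin{thm}\label{thmZ}
The coefficients of $CC_a\cF$ are integers.
\end{thm}

\begin{proof}
We follow Beilinson's argument in \cite[Theorem 5.18]{CC}. Let $Z$ be a component of $SS_a\cF$, and let $(x,\xi)\in Z$ be a smooth closed point of $SS_a\cF$. If $df$ meets $Z$ transversally at $(x,\xi)$ for some function $f$, the coefficient of $Z$ is $\dim\Psi_a(\cF,f)_x\in\bZ$.

Choose $g$ with $dg(x)=\xi$. Let $e$ be the dimension of the intersection of the tangent spaces of $Z$ and of the section $dg$ at $(x,\xi)$. If $p\neq2$ or $e$ is even, adding to $g$ a suitable quadratic form in local parameters makes the intersection transversal. This is \cite[Lemma 5.20]{CC}, which is a statement of linear algebra and does not require $Z$ to be conical.

Suppose that $p=2$ and $e$ is odd. For the constant sheaf on $\bA^1$, linear tests and (\ref{eqzero}) show that $SS_a\Lambda$ lies in the zero section for all $a$. So there are no walls, and Theorem \ref{thmwall} gives $CC_a\Lambda=-[T^*_{\bA^1}\bA^1]$. By Lemma \ref{lmele}.4, the coefficient of $Z\times T^*_{\bA^1}\bA^1$ in $CC_a(\cF\boxtimes\Lambda)$ is the negative of that of $Z$. For this component and the pull-back of $g$, the number $e$ is replaced by $e+1$. The previous case applies.
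\end{proof}

\section{The general Milnor formula and the index formula}\label{s5}

\subsection{Arbitrary functions}

\begin{thm}\label{thmgen}
Let $f$ be any function on $X$, and put $S=df^{-1}(SS_a\cF)\subset X_k$. Then $\Psi_a(\cF,f)$ is supported on $S$, and the refined intersection products satisfy
\begin{equation}
\bigl(CC\,\Psi_a(\cF,f),T^*_{X_k}X_k\bigr)=(CC_a\cF,df)
\quad\text{in }\CH_0(S).
\label{eqgen}
\end{equation}
\end{thm}

By Theorem \ref{thmM}.2, the same then holds for every test.

\begin{proof}
The first assertion is the definition of $SS_a\cF$. Put $\cF'=\cF\otimes\cL(-f/a)$ and $A=CC_a\cF'$. Then $\Psi\cF'=\Psi_a(\cF,f)$. By Lemma \ref{lmele}.2, $A$ is the translate of $CC_a\cF$ by $-df$.

For $|a|<|b|<1$ and any test $g$, we have
\[
\Psi_b(\cF',g)=\Psi_a\bigl(\cF,f+(a/b)g\bigr).
\]
The function on the right has the same reduction as $f$. So $SS_b\cF'$ lies in $T^*X_k|_S$. Apply Theorem \ref{thmwall} to $\cF'$, and sum over the walls above $|a|$. The difference $A^\infty-CC\,\Psi\cF'$ is a sum of terms $(CC_b\cF')^0-(CC_b\cF')^\infty$ with $|b|>|a|$. By Theorem \ref{thmZ}, each of them is zero in the integral Chow group $\CH_n(T^*X_k|_S)$.

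Now apply the Gysin map $\CH_n(T^*X_k|_S)\to\CH_0(S)$ of the zero section. The image of the normal cone $A^\infty$ is by definition the refined intersection of $A$ with the zero section \cite[6.1]{Fu}. This is $(CC_a\cF,df)$.
\end{proof}

\begin{cor}\label{corEP}
If $S$ is proper over $k$, then $\chi(S,\Psi_a(\cF,f))=\deg(CC_a\cF,df)$. In particular, if $X$ is proper over $\cO$, then for every $a$ we have
\begin{equation}
\chi(X_K,\cF)=(CC_a\cF,T^*_{X_k}X_k).
\label{eqEP}
\end{equation}
\end{cor}

\begin{proof}
For a complex with proper support on a smooth separated $k$-scheme, the Euler characteristic is the degree of the intersection of its characteristic cycle with the zero section. This is the main theorem of \cite{Ab1} for the morphism to $\Spec k$; in the projective case it is \cite[Theorem 7.13]{CC}. So the first assertion follows by taking degrees in (\ref{eqgen}). For the second, take $f=0$ and use proper base change.
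\end{proof}

\subsection{The characteristic cycle of nearby cycles}

\begin{cor}\label{corsp}
Let $Y\subset X$ be the closure of the support of $\cF$. Then
\[
CC\,\Psi\cF=\spe CC\cF\quad\text{in }\CH_n(T^*X_k|_{Y_k}).
\]
\end{cor}

\begin{proof}
All the sets $SS_a\cF$ lie over $Y_k$. So the assertion follows from (\ref{eqjump}) and Theorem \ref{thmZ}.
\end{proof}

The rational equivalence cannot be replaced by an equality of cycles.

\begin{ex}
{\rm Let $X=\bA^1_{\cO}$ with coordinate $y$, and let $\cF=\cL(y/b)$ with $0\neq b\in\fm$. By Lemma \ref{lmele}.2, the cycle $CC_b\cF$ is minus the graph of $dy$. For $|a|<|b|$, the cycle $CC_a\cF$ is minus the zero section, and for $|a|>|b|$ it is $0$. So $|b|$ is the only wall. We have $\Psi\cF=0$, whereas $\spe CC\cF\neq0$.}
\end{ex}

For perverse sheaves on projective schemes, the contributions of different walls cannot cancel.

\begin{pr}
Suppose that $X$ is projective over $\cO$ and that $\cF$ is perverse. Then $CC\,\Psi\cF=\spe CC\cF$ as cycles if and only if $\cF$ has no walls.
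\end{pr}

\begin{proof}
If there are no walls, the equality is (\ref{eqjump}). For the converse, let $A\subset T^*X_k$ be irreducible of dimension $n$. Close up the family $\lambda A$ in the projective completion $Q=\bP(T^*X_k\oplus\bA^1)$, and let $Q_\infty$ be the hyperplane at infinity.

The fiber at $\lambda=0$ meets $Q_\infty$ only inside $\overline A\cap Q_\infty$, which has dimension less than $n$. So it has no component in $Q_\infty$. The fiber at $\lambda=\infty$ contains the directions of all non-zero points of $A$. These form a set of dimension $n$ if $A$ is not conical. Hence $\overline{A^0}-\overline{A^\infty}$ is rationally equivalent on $Q$ to an effective cycle, which is non-zero if $A$ is not conical.

By Theorem \ref{thmM}.3, the cycles $CC_{b_i}\cF$ are effective. So if there is a wall, (\ref{eqjump}) shows that the closure of $\spe CC\cF-CC\,\Psi\cF$ has positive degree with respect to an ample line bundle on $Q$.
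\end{proof}

\end{document}
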